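# Exponential mixing for the undamped stochastic nonlinear Schrödinger equation with third-order dispersion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the defocusing Hirota equation on the real line, which contains the modified KdV equation as a special case. It is driven by a compactly supported white-in-time noise of arbitrary size and has no damping. We assume that no linear wave is at rest with respect to the source and that sufficiently many modes are forced. We prove that there is a unique stationary measure and that it attracts all solutions exponentially fast on every right half-line. This measure carries a constant non-zero flux of mass to infinity and is the vanishing-damping limit. The stationary field does not decay in space, so the usual compactness arguments are unavailable. We replace them by a Foiaş–Prodi-type estimate for a normalized reflection coefficient.

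## 1. Introduction

This paper concerns the large-time behavior of the randomly forced equation
$$\partial_tu-i\nu(\partial_x^2u-2|u|^2u)+\partial_x^3u-6|u|^2\partial_xu-c\,\partial_xu=\partial_tW,\qquad x\in\mathbb R. \tag{1.1}$$
This is the cubic nonlinear Schrödinger (NLS) equation with third-order dispersion and self-steepening, in the integrable combination found by Hirota [Hir73]. For $\nu=0$ it is the modified KdV equation. The unforced equation is Hamiltonian and conserves the $L^2$-norm. The real number $c$ is the velocity of the source relative to the medium. We assume that $\nu\in\mathbb R$ and
$$c_0:=c-\nu^2/3>0. \tag{1.2}$$
Equivalently, the group velocity $2\nu k-3k^2-c$ never vanishes. The number $c_0$ may be arbitrarily small.

The noise is $W=\sum_{j\ge1}b_j\beta_j(t)e_j(x)$, where $b_j\ge0$ and the $\beta_j$ are independent standard real Brownian motions. The functions $e_j\in C_c^\infty(\mathbb R;\mathbb C)$ form a *total* family: the only continuous $p$ with $\operatorname{Re}\int pe_j=0$ for all $j$ is $p=0$. We assume that the functions $b_je_j$ are supported in a common bounded interval and that $\sum b_j^2\|e_j\|_{H^k}^2<\infty$ for every $k$. Both conditions hold if the sum is finite. The size of the noise is measured by a number $B$ such that
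$$\sum_j b_j^2\|e^{\cosh x}e_j\|_{L^2}^2\le B. \tag{1.3}$$

Fix $a\in(0,1/2]$ with $800a^2\le c_0$. The phase space is
$$X=L^2(\mathbb R,\phi\,dx),\qquad \phi(x)=e^{ax}+e^{20ax},$$
with norm $\|\cdot\|$. Its elements decay on the right and may grow exponentially on the left. Equation (1.1) is globally well posed in the dense subspace
$$\mathcal S=\{u:(1+e^{10ax})u\in H^k\text{ for all }k\}.$$
The solution map extends by continuity to $X$, and a solution with data in $X$ always means this extension (Appendix A.3). It defines Markov semigroups $\mathfrak P_t$ and $\mathfrak P_t^*$.

Let $\mathrm{Lip}_\ell$ be the set of $f:X\to[-1,1]$ with $|f(u)-f(v)|\le\|u-v\|_{L^2(-\ell,\infty)}$, and let $\|\cdot\|_\ell^*$ be the dual seminorm on measures.

**Main Theorem.** *For every $B>0$ there is an integer $N$, depending only on $B,\nu,c,a$ and the family $\{e_j\}$, such that the following holds whenever $b_j\ne0$ for $j\le N$.*

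*(i) Equation (1.1) has a unique stationary measure $\mu\in\mathcal P(X)$. There is $\gamma>0$ such that, for all $\ell>0$, $\lambda\in\mathcal P(X)$ and $t\ge0$,*
$$\|\mathfrak P_t^*\lambda-\mu\|_\ell^*\le C_\ell\,e^{-\gamma t}\Big(1+\int_X\|u\|^2\lambda(du)\Big).$$

*(ii) The measure $\mu$ is concentrated on $H^2_{\rm loc}$. If $p$ is real, vanishes near $-\infty$ and has $p'\in C_c^\infty$, then*
$$\int_X\int_{\mathbb R}\Big[p'\big(3|u_x-\tfrac{i\nu}3u|^2+3|u|^4+c_0|u|^2\big)-p'''|u|^2\Big]dx\,\mu(du)=\sum_jb_j^2\int p|e_j|^2dx.$$

*(iii) Let $u^\alpha$ solve (1.1) with a damping term $\alpha u$ added to the left-hand side, and let $u^\alpha_0=u_0\in\mathcal S$. Then, for every $\ell$,*
$$\lim_{\alpha\downarrow0}\ \limsup_{t\to\infty}\|\mathrm{Law}(u_t^\alpha)-\mu\|_\ell^*=0.$$

No relation between $B$ and $c_0$ is required. The total mass of a solution grows linearly in time, and the only way to lose memory is to radiate it. By (ii), the mean flux of mass through every point to the left of the source equals the injection rate. Thus the stationary field stays of order one on a whole half-line. Part (iii) says that the limits $t\to\infty$ and $\alpha\to0$ commute. The theorem also holds for the real defocusing modified KdV equation (Remark 2.8).

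Condition (1.2) is essential to the proof. We do not treat the undamped NLS equation without third-order terms, which always has waves at rest.

The ergodic theory of white-forced dispersive equations has so far relied on damping. Polynomial mixing for the weakly damped NLS equation was proved on an interval in [DO05] and on $\mathbb T^3$ in [LLS26]. Unique ergodicity for the damped periodic KdV equation was proved in [GMR21]. With bounded noise on the circle, exponential rates are known for both damped equations [CXZZ25, CXZZ26].

Our starting point is the work of Nersesyan and Pan [NP26]. Using the weighted method of [NZ24], they prove polynomial mixing for the NLS equation on the line with any positive damping. This raises the question of whether a dispersive equation on the line needs damping at all. Results for the Burgers equation, such as [BCK14], rest on dissipation in shocks. In the Hamiltonian models of [JP98, EPR99], the nonlinear part is finite-dimensional and the radiation field is linear. We know of no earlier mixing theorem for a conservative nonlinear dispersive PDE with additive noise and no dissipative term.

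Exponential weights make the linear part of (1.1) dissipative, as is known from [Kat83, PW94]. This gives a Lyapunov function, but it does not control the difference of two solutions. The equation for the difference has a potential of size $|u||u_x|$ on the whole left half-line, most of which the noise does not reach. In [NP26] the corresponding term is small at infinity because the damped solution decays. Here it is not.

We therefore compare solutions through their right reflection coefficients, on two lines in the upper half-plane. These data are meaningful without decay at $-\infty$, as in the work of Rybkin and Grudsky–Rybkin on KdV [Ryb11, GR15]. The proof then has three new ingredients.

1. The noise acts on the difference of reflection coefficients as a compact term plus a multiplier of order one. We remove the multiplier by normalizing with the Weyl solution. A monotonicity formula shows that the normalized distance still contracts under the unforced flow, for solutions of any size.
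2. Finitely many modes control the compact term, unless the Dirac operator on the left half-line has discrete spectrum. The a priori bounds keep solutions away from this case most of the time.
3. The constants above are exponentially large in $\|u\|$. A steep spatial weight shows that the distance nevertheless grows at a rate of order $\|u\|^3$. This matches the tails of $\|u\|$ and yields the exponential rate.

The principle of compensating a compact term by controls with dense range comes from [KNS20, LL26]. The last step combines generalized couplings [BKS20] with the weak Harris argument [HMS11].

Section 2 proves the Foiaş–Prodi estimate, Section 3 the growth estimate, and Section 4 the Main Theorem. A priori bounds and well-posedness are in the Appendix.

### Notation

The substitution $u\to e^{i\nu x/3}u$ preserves our assumptions on the noise. It turns (1.1) into
$$du=\mathsf F(u)dt+dW,\qquad \mathsf F(u)=-u_{xxx}+(6|u|^2+c_0)u_x+i\omega u, \tag{1.4}$$
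with $\omega\in\mathbb R$. From now on we work with (1.4) and write $c$ for $c_0$.

*Functions.* For $u,v\in X$ we put $w=u-v$ and $M=1+\|u\|+\|v\|$. We write $x_-=\max(-x,0)$ and
$$n_u(x)=1+\|u\|_{L^2(x-1,x)}^2,\qquad \|u\|_\circ=\|(e^{ax}+e^{8ax})u\|_{L^2},$$
$$\mathcal E(u)=\int\phi\,(|u_x|^2+|u|^4+|u|^2)dx,\qquad \mathcal W(u)=\exp\big((1+\|u\|^2)^{3/4}\big).$$
Then $n_u(x)\le CM^2e^{ax_-}$ and $\|u\|_{L^1(x,\infty)}\le CMe^{ax_-/2}$. On balls of $X$, the norm $\|\cdot\|_\circ$ induces the topology of $L^2_{\rm loc}$.

*Spectral parameter.* We write $z=\xi+iy$, $\Gamma_y=\mathbb R+iy$ and $|F|_y=\|F\|_{L^2(\Gamma_y)}$. *The strip* is $\{2a\le y\le4a\}$, and $\Gamma=\Gamma_{2a}\cup\Gamma_{4a}$ is its boundary. With the Pauli matrices $\sigma_j$, we set $\alpha^*(z)=\sigma_1\overline{\alpha(\bar z)}$ for vectors and $F^*(z)=\sigma_1\overline{F(\bar z)}\sigma_1$ for matrices.

*Miscellaneous.* $D_h$ is the derivative in the direction $h$. The generator of two solutions driven by the same noise is
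$$\mathcal G=D_{(\mathsf F(u),\mathsf F(v))}+\tfrac12\sum_jb_j^2D^2_{(e_j,e_j)}.$$
The letter $\Theta$ denotes any quantity $\exp(CM^{4/3})$. We write $\Theta_L$ if $C$ may depend on the parameter $L$ introduced below.

## 2. Foiaş–Prodi estimate

In this section, constants depend on the noise only through $B$ and the family $\{e_j\}$.

### 2.1. Scattering data

For $u\in X$, consider the Zakharov–Shabat system
$$\psi'=U\psi,\qquad U=iz\sigma_3+Q_u,\qquad Q_u=\begin{pmatrix}0&u\\ \bar u&0\end{pmatrix}. \tag{2.1}$$
We have $U^*=U$, and every solution satisfies
$$(|\psi_2|^2-|\psi_1|^2)'=2y|\psi|^2. \tag{2.2}$$
The Jost solution $J=e^{izx}\hat J$ is defined for $y>-5a$ by
$$\hat J_1(x)=1-\int_x^\infty u\hat J_2\,ds,\qquad \hat J_2(x)=-\int_x^\infty e^{2iz(s-x)}\bar u\hat J_1\,ds.$$
For fixed $x$, $\hat J$ is analytic in $z$ and bounded on $y\ge-4a$. For $y\ge0$, Gronwall's inequality and Plancherel's theorem give
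$$|\hat J|\le Ce^{\|u\|_{L^1(x,\infty)}},\qquad |\hat J(x,\cdot)-(1,0)^T|_y\le C\|u\|_{L^2(x,\infty)}e^{\|u\|_{L^1(x,\infty)}}. \tag{2.3}$$

We use two facts from Weyl theory (see [Wei87]).

- **(W1)** For $y>0$, system (2.1) has, up to a factor, exactly one solution $\psi\in L^2(-\infty,0)$. The function $m=\psi_1/\psi_2$ is analytic in $z$, and $|m|<1$.
- **(W2)** Suppose $m(0,\cdot)$ continues meromorphically across $\mathbb R$, with $|m|=1$ there. Then the operator $-i\sigma_3(\partial_x-Q_u)$ on $(-\infty,0)$, with a self-adjoint boundary condition, has compact resolvent. Indeed, its Titchmarsh–Weyl function is a Cayley transform of $m$, so its spectral measure has discrete support.

Normalize $\psi=e^{-izx}\hat\psi$ by $\hat\psi_2=\exp(-\int_x^\infty\bar um)$, and put
$$\rho=|\psi_2|^2-|\psi_1|^2=2y\int_{-\infty}^x|\psi|^2ds.$$
Letting $x\to\infty$ gives $\det(J,\psi)=\det(J,J^*)=1$. Hence, for $0<y<5a$,
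$$\psi=RJ+J^*,\qquad R(z)=\lim_{x\to\infty}e^{-izx}\psi_1.$$
The analytic function $R=R_u$ is the reflection coefficient. We write $\delta R=R_u-R_v$ and
$$[\alpha,\beta]_g=\det(Q_g\alpha,\beta)=g\alpha_2\beta_2-\bar g\alpha_1\beta_1.$$

By (2.2) and (W1), $m$ is the only solution of $m'=2izm+u-\bar um^2$ with $|m|\le1$ on $\mathbb R$. The Arzelà–Ascoli theorem then shows that, for fixed $z$, the functions $m$, $\psi$ and $\rho$ converge locally uniformly in $x$ when $u$ converges weakly in $X$.

**Lemma 2.1.** *Let $u,v\in X$.*

*(a) In the strip, $\rho\le e^{2yx}$, $|\psi|^2\le Cn_u\rho$ and $|J||\psi|\le Cn_u$.*

*(b) For every $y\ge a$, $|m(x,\cdot)|_y^2\le\pi e^{-ax}\|u\|^2$.*

*(c) In the strip, for $-\infty\le x_0<\infty$,*
$$\delta R=\det(\psi_u,\psi_v)(x_0)+\int_{x_0}^\infty[\psi_u,\psi_v]_w\,dx,$$
*where the first term is zero if $x_0=-\infty$. The $L^2(\Gamma_y)$-norm of the integral is at most $CM^4\|e^{2yx+3ax_-}w\|_{L^2(x_0,\infty)}$. In particular, $|\delta R|_y\le CM^4\|w\|_\circ$.*

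*Proof.* (a) By (2.2), $e^{-2yx}\rho$ is increasing, and its limit is at most $1$. On $[x-1/n_u(x),x]$ we have $\int|u|\le1$, so $|\psi|$ is comparable to $|\psi(x)|$ there. This gives the second bound. Finally, (2.2) gives $|J_2|\le|J_1|$, so
$$1=|\det(J,\psi)|\ge|J_1|(|\psi_2|-|\psi_1|)\ge|J|\rho/(2|\psi|).$$

(b) This is a weighted form of the nonlinear Plancherel identity. By Fatou's lemma we may take $u\in C_c^\infty$. Then $m=iu/(2z)+O(z^{-2})$ in the upper half-plane, so $\int_{\Gamma_y}2\operatorname{Re}(\bar um)d\xi=\pi|u|^2$. The function $k=-\log(1-|m|^2)\ge|m|^2$ satisfies $k'\le-4yk+2\operatorname{Re}(\bar um)$. Therefore
$$\int_{\Gamma_y}k\,d\xi\le\pi\int_{-\infty}^xe^{-4y(x-s)}|u(s)|^2ds\le \pi e^{-ax}\|u\|^2.$$

(c) We have $\det(\psi_u,\psi_v)'=[\psi_u,\psi_v]_w$. The determinant tends to $\delta R$ at $+\infty$ and, by (a), to $0$ at $-\infty$. Also $|\hat\psi|\le CMe^{ax_-/2}$. Using $\hat\psi_1=m\hat\psi_2$, part (b), and $\hat\psi_2'=\bar u\hat\psi_1$, we get
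$$|\hat\psi(x,\cdot)-(0,1)^T|_y\le CM^3e^{ax_--ax/2}.$$
Hence
$$\big|[\psi_u,\psi_v]_w-e^{-2izx}w\big|_y\le CM^4|w(x)|\,e^{2yx+3ax_-}e^{-a|x|/2}.$$
Apply the Cauchy–Schwarz inequality to this remainder and Plancherel's theorem to the main term. ∎

Variation of constants gives
$$\begin{gathered}D_hR=\int_{\mathbb R}[\psi,\psi]_h,\qquad D_h\psi=J\int_{-\infty}^x[\psi,\psi]_h+\psi\int_x^\infty[J,\psi]_h,\\ D_hJ=\psi\int_x^\infty[J,J]_h-J\int_x^\infty[J,\psi]_h.\end{gathered} \tag{2.4}$$
On bounded subsets of $X\cap L^2$ the function $n_u$ is bounded. Iterating (2.4) shows that there the $k$-th derivatives of $\psi$ and $J$ are $O(\rho^{1/2}(1+x_-)^{k})$ and $O(\rho^{-1/2}(1+x_-)^{k})$, respectively. So $R$, $\psi$ and $J$ are smooth functions of $u\in X\cap L^2$, with bounds uniform in the strip.

Put $\Omega=8z^3+2cz+\omega$. Let $V=V^*$ be the traceless matrix with
$$V_{11}=\tfrac i2\Omega+2iz|u|^2+\bar uu_x-u\bar u_x,\qquad V_{12}=(4z^2+c)u-2izu_x-u_{xx}+2|u|^2u.$$
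A direct computation gives the Lax relation $Q_{\mathsf F(u)}=V'+VU-UV$. Thus $[\alpha,\psi]_{\mathsf F(u)}=\det(V\psi,\alpha)'$ for every solution $\alpha$ of (2.1). Inserting this in (2.4), we obtain for $u\in\mathcal S$
$$D_{\mathsf F(u)}R=i\Omega R,\qquad D_{\mathsf F(u)}\psi=(V+\tfrac i2\Omega)\psi. \tag{2.5}$$
Since $D_{\mathsf F(u)}R$ is bounded, $R=O(|\xi|^{-3})$ in the strip when $u\in\mathcal S$.

Define the matrix $Y$ by $Y=(J,\psi)$ for $y>3a$, by $Y=(J,J^*)$ for $|y|<3a$, and by the symmetry $Y^*=Y$ for $y<-3a$. Put $E=Y_uY_v^{-1}-I$. The next lemma is a one-sided version of the expansions in [GK80].

**Lemma 2.2.** *For $u,v\in X$ we have $E=\mathcal C+\mathcal C^*$, where*
$$\mathcal C(x,z)=\frac1{2\pi i}\int_{\Gamma_{3a}}\frac{\delta R(\zeta)\,J_u(x,\zeta)\,(-J_{v,2},J_{v,1})(x,\zeta)}{\zeta-z}\,d\zeta. \tag{2.6}$$
*For $u,v\in\mathcal S$, $x_0\in\mathbb R$ and $2a\le y\le4a$,*
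$$\|e^{2yx}w\|_{L^2(x_0,\infty)}\le e^{C(x_0)M}|\delta R|_y. \tag{2.7}$$

*Proof.* Since $\psi=RJ+J^*$, the jump of $E$ across $\Gamma_{3a}$ is the numerator in (2.6). So $E-\mathcal C-\mathcal C^*$ is entire. The function $E$ is bounded in $z$, because $Ye^{-izx\sigma_3}$ is bounded and has determinant $1$. The function $\mathcal C$ is bounded, because the contour can be moved within the strip. Both tend to zero as $z\to i\infty$. Liouville's theorem gives the identity.

Next, $E'=iz(\sigma_3E-E\sigma_3)+Q_w+Q_uE-EQ_v$. Let $z\to i\infty$ in the $(1,2)$ entry, in the sense of distributions in $x$, and then move the contour. This gives
$$\pi w=\int_{\Gamma_y}\delta R\,J_{u,1}J_{v,1}\,d\xi+\overline{\int_{\Gamma_y}\delta R\,J_{u,2}J_{v,2}\,d\xi}.$$
By (2.3), for $x\ge x_0$ the right-hand side equals $\int_{\Gamma_y}\delta R\,e^{2izx}d\xi+O(e^{CM-2yx-10ax}|\delta R|_y)$. This proves (2.7). ∎

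### 2.2. A contracting functional

Fix $0\le\chi_0\in C_c^\infty(-2,-1)$ with $\int\chi_0^3=1$. For $L\ge1$ set $\chi(x)=L^{-1}\chi_0^3(x/L)$ and
$$\mathcal N_u(z)=\exp\int\chi(x)\log\rho(x,z)\,dx.$$
Since $\rho\ge C^{-1}e^{2yx-2\|u\|_{L^1(x-1,\infty)}}$, we have $e^{-C_LM}\le\mathcal N_u\le1$. Let $\varpi=(\mathcal N_u\mathcal N_v)^{-1}$ on $\Gamma_{2a}$ and $\varpi=1$ on $\Gamma_{4a}$. Define
$$\Phi(u,v)=\int_\Gamma\varpi|\delta R|^2d\xi,\qquad \mathcal D(u,v)=\int_\Gamma(1+\xi^2)\varpi|\delta R|^2d\xi.$$
The three-lines theorem and Lemmas 2.1 and 2.2 give, for $u,v\in\mathcal S$,
$$|\delta R|_{3a}^2\le\Phi,\qquad e^{-C_\ell M}\|w\|^2_{L^2(-\ell,\infty)}\le\Phi\le e^{C_LM}\|w\|_\circ^2. \tag{2.8}$$

**Lemma 2.3.** *There are $\gamma_1,L_*>0$, depending only on $a$ and $c$, such that for $L\ge L_*$, $u,v\in\mathcal S$ and $z\in\Gamma$,*
$$D_{(\mathsf F(u),\mathsf F(v))}\big(\varpi|\delta R|^2\big)\le-6\gamma_1(1+\xi^2)\,\varpi|\delta R|^2.$$

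*Proof.* We have $\operatorname{Re}(i\Omega)=-2y(12\xi^2-4y^2+c)$, which settles the case of $\Gamma_{4a}$.

Let $y=2a$, and let $\dot\rho$ be the variation of $\rho$ when $\psi$ varies by $V\psi$. The terms $\operatorname{Re}(i\Omega)$ coming from (2.5) cancel in $|\delta R|^2/(\mathcal N_u\mathcal N_v)$. So it suffices to prove
$$\int\chi\,\frac{\dot\rho}{2y\rho}\,dx\ge6\xi^2+\frac c2. \tag{2.9}$$
Put $S=|\psi|^2/\rho\ge1$, $P=\psi_1\bar\psi_2/\rho$, $P_1=\operatorname{Re}(\bar uP)$ and $P_2=\operatorname{Re}(i\bar uP)$. By (2.1),
$$P'=2i\xi P+uS-2ySP,\qquad 4P_1=S'+2y(S^2-1). \tag{2.10}$$
The formula for $V$ and the first identity in (2.10) give
$$\begin{aligned}\frac{\dot\rho}{2y\rho}&=(12\xi^2-4y^2+c+2|u|^2)S+16\xi P_2-4\operatorname{Re}(\bar u_xP)\\&=(12\xi^2-4y^2+c+6|u|^2)S+24\xi P_2-8ySP_1-4P_1'.\end{aligned}$$
As $|P|\le S/2$, we have $6|u|^2S\ge24(P_1^2+P_2^2)/S$. Also $6\xi^2S+24\xi P_2+24P_2^2/S\ge0$. The second identity in (2.10) gives
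$$\frac{24P_1^2}S-8ySP_1-4P_1'=\frac{3S'^2}{2S}-\frac{6yS'}S-S''+y^2\Big(2S^3-8S+\frac6S\Big).$$
Since $S'^2/2-6yS'\ge-18y^2$ and $S\geq1$, it follows that
$$\frac{\dot\rho}{2y\rho}\ge(6\xi^2+c-24y^2)S+2y^2S^3+\frac{S'^2}S-S''.$$
Finally, integration by parts and Young's inequality yield
$$\int\chi\Big(\frac{S'^2}S-S''\Big)\ge-\int\frac{\chi'^2}{4\chi}S\ge-2y^2\int\chi S^3-C\int\frac{|\chi'|^3}{\chi^2}.$$
The last integral is $O(L^{-3})$, and $24y^2\le c/8$. This proves (2.9) for large $L$. ∎

### 2.3. The Itô correction

**Lemma 2.4.** *Let $g\in C_c^\infty$ with $\|e^{\cosh x}g\|_{L^2}\le1$, and let $D=D_{(g,g)}$. For $u,v\in\mathcal S$,*
$$\int_\Gamma\big|D(\varpi|\delta R|^2)\big|\le\Theta_L\Phi,\qquad \int_\Gamma\big|D^2(\varpi|\delta R|^2)\big|\le e^{-L}\Theta\Phi+\Theta_L|\delta R|_{3a}\Phi^{1/2}.$$

*Proof.* Call a function of $x$ *tame* if, for every $\varepsilon>0$, it is bounded by $\exp(\varepsilon\cosh x+C_\varepsilon M^{4/3})$, uniformly in $g$ and in the strip. Tame functions form an algebra. If $F$ is tame, then $\int|gF|\le\Theta$ and $\int_{-\infty}^{-L}|gF|\le e^{-L}\Theta$. By Young's inequality, $\exp(CMe^{|x|/4})$ is tame. Hence $\psi$, $J$, $1/\rho$ and $R$ are tame. By (2.4), so are their derivatives under $D$.

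*Step 1: the upper line.* By (2.4),
$$D\delta R=\int[\psi_u-\psi_v,\psi_u+\psi_v]_g\,dx.$$
The Cauchy integral is bounded from $L^2(\Gamma_{3a})$ to $L^2(\Gamma_y)$ uniformly in $y$, boundary values included. So (2.6) bounds $|E(x,\cdot)|_y$ by a tame function times $|\delta R|_{3a}$. Above $\Gamma_{3a}$ we have $\psi_u-\psi_v=E\psi_v$, and therefore
$$|D\delta R|_y\le\Theta|\delta R|_{3a},\qquad 3a\le y\le4a.$$
Differentiate (2.6) and use this bound for $y=3a$. We find that $|DE(x,\cdot)|_y$ is also bounded by a tame function times $|\delta R|_{3a}$. Thus $|D^2\delta R|_{4a}\le\Theta|\delta R|_{3a}$, which settles the contribution of $\Gamma_{4a}$. This step is valid for all $u,v\in X$.

*Step 2: the lower line.* On $\Gamma_{2a}$ we have $J_u-J_v=EJ_v$ and $\psi_u-\psi_v=E\psi_v+\delta R\,J_u$. With $k_u=\int[J_u,\psi_u]_g\,dx$, this gives
$$D\delta R=(k_u+k_v)\delta R+K,\qquad K=\int\big([E\psi_v,\psi_u+\psi_v]_g+\delta R\,[EJ_v,\psi_v]_g\big)dx. \tag{2.11}$$
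By Step 1, $|K|_{2a}+|DK|_{2a}\le\Theta|\delta R|_{3a}$.

The normalization cancels the multiplier $k_u+k_v$. Indeed, (2.4) can be written as
$$D\psi(x)=k_u\psi(x)+J(x)\int_{-\infty}^x[\psi,\psi]_g\,dx'-\psi(x)\int_{-\infty}^x[J,\psi]_g\,dx'.$$
Put $s_u=2\operatorname{Re}k_u-D\log\mathcal N_u$. Only the last two terms contribute to $s_u$. So $s_u$ and $Ds_u$ are integrals of tame factors against $\chi(x)|g(x')|$ over $x'\le x\le-L$. Hence $|s_u|+|Ds_u|\le e^{-L}\Theta$. Now
$$D(\varpi|\delta R|^2)=(s_u+s_v)\varpi|\delta R|^2+2\varpi\operatorname{Re}(\overline{\delta R}K). \tag{2.12}$$
Differentiating once more and using (2.8) proves the lemma. ∎

We may apply Itô's formula to $\varpi|\delta R|^2$ for each $z$ and integrate over $\Gamma$. This is justified by Lemma 2.4 and the bound $R=O(|\xi|^{-3})$. Lemmas 2.3 and 2.4, (1.3) and Young's inequality give
$$\mathcal G\Phi\le-5\gamma_1\mathcal D+e^{-L}\Theta\Phi+\Theta_L|\delta R|_{3a}^2. \tag{2.13}$$

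### 2.4. Control by finitely many modes

**Lemma 2.5.** *Let $v\in X$ and $f\in L^1(\Gamma)$ satisfy $\operatorname{Re}\int_\Gamma f\,D_{e_j}R_v\,d\xi=0$ for all $j$. Then either $\int_\Gamma fe^{-2izx}d\xi=0$ for all $x$, or $n_v(x)\to\infty$ as $x\to-\infty$.*

*Proof.* Write $\langle F\rangle=\int_\Gamma fF\,d\xi$. By (2.4) and totality,
$$\langle\psi_2^2(x,\cdot)\rangle=\overline{\langle\psi_1^2(x,\cdot)\rangle},\qquad x\in\mathbb R. \tag{2.14}$$
For $\operatorname{Im}\zeta<2a$ put $H(x,\zeta)=\langle\psi\psi^T/(z-\zeta)\rangle$. Then
$$H'=U(\zeta)H+HU(\zeta)^T+2i\operatorname{diag}\big(\langle\psi_1^2\rangle,-\langle\psi_2^2\rangle\big).$$
By (2.14), $H^*$ satisfies the same equation. So for $|\operatorname{Im}\zeta|<2a$ the symmetric matrix $G=H-H^*$ solves $G'=UG+GU^T$. Lemma 2.1(a) gives $G=O(e^{3ax})$ at $-\infty$. The determinant of $G$ is constant in $x$, hence zero. Therefore $G=\alpha\alpha^T$, where $\alpha\in L^2(-\infty,0)$ solves (2.1) at $\zeta$.

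*Case 1: $G(0,\cdot)\not\equiv0$.* By (W1), $m(0,\zeta)=G_{12}(0,\zeta)/G_{22}(0,\zeta)$ for $0<\operatorname{Im}\zeta<2a$. So $m(0,\cdot)$ continues meromorphically across $\mathbb R$. For real $\zeta$, the quantity $|\alpha_2|^2-|\alpha_1|^2$ is constant, hence zero, and so $|m|=1$. By (W2), the half-line operator has compact resolvent.

Suppose that $n_v(x_k)$ is bounded along some sequence $x_k\to-\infty$. Translate a fixed non-zero element of $C_c^\infty((-1,0);\mathbb C^2)$ by $x_k$. The translates are bounded in the graph norm and have no convergent subsequence in $L^2$. This is impossible, so the second alternative holds.

*Case 2: $G(0,\cdot)\equiv0$.* Then $H=H^*$ for all $x$. So $H(x,\cdot)$ extends to a bounded entire function which vanishes at $-i\infty$. Hence $\langle\psi_2^2/(z-\zeta)\rangle=0$ for $\operatorname{Im}\zeta<2a$.

The function $\hat\psi_2(x,z)^{-2}$ is bounded and analytic for $y>0$. Represent $\hat\psi_2^{-2}/(1-i\varepsilon z)$ by its Cauchy integral over $\Gamma_a$ and use Fubini's theorem. This gives $\langle e^{-2izx}/(1-i\varepsilon z)\rangle=0$. Letting $\varepsilon\downarrow0$ gives the first alternative. ∎

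Write $\partial_j\Phi=D_{(0,e_j)}\Phi$. By an *average* we mean a finite convex combination $\bar n(v)=\sum_{k\ge0}\vartheta_kn_v(-k)$.

**Lemma 2.6.** *For any $L,r,\eta>0$ with $L\ge 1$, there are $N,\Lambda,\delta>0$ and an average $\bar n$ such that*
$$|\delta R|_{3a}^2\le\eta\mathcal D+\eta\,\bar n(v)\Phi+\Lambda\sum_{j\le N}|\partial_j\Phi|^2$$
*for all $u,v\in\mathcal S$ with $\|u\|,\|v\|\le r$ and $\Phi(u,v)\le\delta$.*

*Proof.* *Step 1: choice of $\bar n$.* Let $\mathcal F$ be the set of functions $F$ such that $zF$ belongs to the Hardy space $H^2$ of the strip and
$$|F|_{3a}=1,\qquad\int_\Gamma(1+\xi^2)|F|^2d\xi\le1/\eta.$$
This set is weakly compact. Indeed, weak convergence is locally uniform inside the strip and $|zF|_{3a}$ is bounded, so the convergence is strong in $L^2(\Gamma_{3a})$.

Let $\mathcal K$ be the set of $v$ with $\|v\|\le r$ for which there are $\|u\|\le r$ and $F\in\mathcal F$ with
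$$\operatorname{Re}\int_\Gamma\varpi\bar F\,D_{e_j}R_v\,d\xi=0\quad\text{for all }j. \tag{2.15}$$
When $u$ and $v$ converge weakly, $\varpi D_{e_j}R_v$ converges pointwise and boundedly. So the integral in (2.15) is jointly weakly continuous in $(u,v,F)$, and $\mathcal K$ is weakly compact.

For $v\in\mathcal K$, apply Lemma 2.5 with $f=\varpi\bar F\in L^1\cap L^2$. By the Paley–Wiener theorem, $F$ is an $L^2(\Gamma)$-limit of functions $\int g(x)e^{-2izx}dx$ with $g\in C_c$. The first alternative would therefore give $\int_\Gamma\varpi|F|^2=0$, which is false. Hence $n_v(-k)\to\infty$ for every $v\in\mathcal K$.

By Fatou's lemma, $\sup_k\int n_v(-k)\lambda(dv)=\infty$ for each $\lambda\in\mathcal P(\mathcal K)$. The functions $v\mapsto n_v(-k)$ are weakly lower semicontinuous. The minimax theorem [Fan53] gives
$$\sup_{\bar n}\min_{\mathcal K}\bar n=\min_{\lambda\in\mathcal P(\mathcal K)}\sup_{\bar n}\int\bar n\,d\lambda=\infty.$$
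Fix an average with $\bar n>1/\eta$ on $\mathcal K$. If $\mathcal K$ is empty, any average will do.

*Step 2: contradiction.* Suppose that for each integer $n$ the inequality fails at some $(u_n,v_n)$ with $N=\Lambda=1/\delta=n$. Then $F_n=\delta R_n/|\delta R_n|_{3a}$ belongs to $\mathcal F$, and $\bar n(v_n)\le1/\eta$ by (2.8). Also $\partial_j\Phi/|\delta R_n|_{3a}\to0$ for each $j$. On the ball,
$$\partial_j\Phi=-2\operatorname{Re}\int_\Gamma\varpi\,\overline{\delta R}\,D_{e_j}R_v\,d\xi+O(\Phi),$$
and $\Phi/|\delta R_n|_{3a}\le(\Phi/\eta)^{1/2}\to0$. So a weak limit point $(u,v,F)$ satisfies (2.15) and $\bar n(v)\le1/\eta$. This contradicts the choice of $\bar n$. ∎

**Proposition 2.7.** *For every $\eta>0$ there are $L,N,\Lambda,\delta>0$ and an average $\bar n$ such that, with $\mathcal L=\mathcal W+\bar n$,*
$$\mathcal G\Phi\le\big(-4\gamma_1+\eta\mathcal L(u)+\eta\mathcal L(v)\big)\Phi+\Lambda\sum_{j\le N}|\partial_j\Phi|^2$$
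*for all $u,v\in\mathcal S$ with $\Phi(u,v)\le\delta$.*

*Proof.* Every quantity $\exp(CM^{4/3})$ is $o(\mathcal W(u)+\mathcal W(v))$ as $M\to\infty$. In (2.13), first choose $L\ge L_*$ so that $e^{-L}\Theta\le\frac\eta2(\mathcal W(u)+\mathcal W(v))$ for all $u,v$. Then choose $r$ so that $\Theta_L\le\frac\eta2(\mathcal W(u)+\mathcal W(v))$ when $\|u\|\vee\|v\|>r$. In that region the claim follows from (2.8). When $\|u\|,\|v\|\le r$, the factor $\Theta_L$ is bounded, and Lemma 2.6 with a smaller $\eta$ applies. ∎

**Remark 2.8.** We have $\Phi(\bar u,\bar v)=\Phi(u,v)$. So for real $u,v,e_j$, the derivative of $\Phi$ in the direction $(0,ie_j)$ vanishes. Suppose that $\nu=0$ and that the $e_j$ are real and total among real functions. Apply Lemma 2.6 to the family $\{e_j,ie_j\}$. The rest of the proof then gives the Main Theorem in the space of real-valued functions.

From now on we fix $L,N,\Lambda,\delta,\bar n$ corresponding to $\eta=\gamma_1/K_1$, where $K_1$ is the constant in Lemma A.1(iii). This is the integer $N$ of the Main Theorem. Constants may henceforth depend on the noise in any way.

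## 3. Growth estimate for the distance between solutions

Proposition 2.7 gives a negative mean growth rate for $\Phi$. It gives no exponential moments, because $\mathcal W$ is too large. These are supplied by the next result.

**Proposition 3.1.** *There are $A,C_*,\theta_0>0$ with the following property. Put $\Xi=\Phi\exp(A\|u\|^3+A\|v\|^3)$. If $u,v$ solve (1.4) with the same noise and data in $\mathcal S$, then for $0<\theta\le\theta_0$ and $t\ge0$,*
$$\mathbb E\,\Xi_1^\theta\le\Xi_0^\theta\exp\theta\big(C_*-\|u_0\|^3-\|v_0\|^3\big),\qquad \mathbb E\,\Xi_t^\theta\le\Xi_0^\theta\exp\big(\theta C_*(M_0^3+t)\big).$$

*Proof.* *Step 1: the noise sees only a half-line.* Let the noise be supported in $[x_0,-x_0]$, with $x_0<0$, and put $|w|_+=\|e^{8ax}w\|_{L^2(x_0,\infty)}$. Let $\tilde\Phi$ be the integral over $\Gamma_{2a}$ in the definition of $\Phi$, with $L$ replaced by $L+|x_0|$. We claim that, for some $C_1\ge1$,
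$$e^{-C_1M}\Phi\le\tilde\Phi+|w|_+^2\le e^{C_1M}\Phi,\qquad\|w\|_{L^2(x_0-2,x_0)}^2\le e^{C_1M}\tilde\Phi, \tag{3.1}$$
$$\mathcal G\tilde\Phi\le\tilde\Phi+e^{C_1M}|w|_+^2. \tag{3.2}$$

In view of (2.7), the only point to check in (3.1) is $|\delta R|_{4a}\le e^{CM}(|\delta R|_{2a}+|w|_+)$. By Lemma 2.1(b), the function
$$e^{2izx_0}\det(\psi_u,\psi_v)(x_0)=\hat\psi_{u,2}\hat\psi_{v,2}(m_u-m_v)(x_0)$$
belongs to the Hardy space of $\{y>a\}$. Its norm on $\Gamma_{4a}$ is therefore at most its norm on $\Gamma_{2a}$. Now apply Lemma 2.1(c) on both lines.

For (3.2) we return to (2.11) and (2.12), with $g$ supported in $[x_0,-x_0]$. Now $s_u=s_v=0$, and all tame factors which occur are at most $e^{CM}$. For $x\ge x_0$ and $y=2a$, the matrix $E$ is built from $J$ and $J^*$. So $E$ and $DE$ do not change if $u,v$ are replaced by $u^+=u\mathbf 1_{x\ge x_0}$ and $v^+=v\mathbf 1_{x\ge x_0}$. Step 1 of Lemma 2.4 and Lemma 2.1(c) then give
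$$|K|_{2a}+|DK|_{2a}\le e^{CM}|R_{u^+}-R_{v^+}|_{3a}\le e^{CM}|w|_+.$$
Thus $|D^2\tilde\Phi|\le e^{CM}|w|_+(\tilde\Phi^{1/2}+|w|_+)$. Together with Lemma 2.3, this proves (3.2).

*Step 2: a steep weight.* Let $\lambda\ge1$ and $\kappa=C_1\lambda$. Choose smooth non-decreasing functions $\zeta_0,\zeta_1$, constant outside the indicated intervals, such that $\zeta_0$ rises from $0$ to $1$ on $[x_0-2,x_0-1]$ and $\zeta_1$ rises from $-1$ to $1$ on $[x_0-1,x_0]$. Put $p=\zeta_0e^{16ax+\kappa\zeta_1}$ and $I=\int p|w|^2$. Then
$$p'\ge16ap,\qquad|p'''|\le C\kappa^3p+Ce^{-\kappa}\mathbf 1_{[x_0-2,x_0-1]},\qquad I\ge e^\kappa|w|_+^2.$$
The difference satisfies
$$w_t=-w_{xxx}+(6|u|^2+c)w_x+6(|u|^2-|v|^2)v_x+i\omega w.$$
With $I_1=\int p|w_x|^2$ and $q=(|u|+|v|)(|u_x|+|v_x|)$, we obtain
$$\dot I\le-48aI_1+\int p'''|w|^2+C\int pq|w|^2.$$
Since $p$ is non-decreasing, $\sup p|w|^2\le2(II_1)^{1/2}$. Writing $\mathcal E=\mathcal E(u)+\mathcal E(v)$, we also have $\|q\|_{L^2(x_0-2,\infty)}\le CM^{1/2}\mathcal E^{3/4}$. Therefore
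$$C\int pq|w|^2\le CM^{1/2}\mathcal E^{3/4}I^{3/4}I_1^{1/4}\le48aI_1+CM\mathcal EI.$$
Let $\Psi=\tilde\Phi+I$. By (3.1), (3.2) and the choice of $\kappa$, as long as $M\le\lambda$ we have
$$\mathcal G\Psi\le C(\lambda^3+\lambda\mathcal E)\Psi,\qquad e^{-C\lambda}\Phi\le\Psi\le e^{C\lambda}\Phi.$$

*Step 3: conclusion.* Let $\lambda\ge CM_0$. By Lemma A.1(ii), outside an event of probability $Ce^{-\lambda^3/C}$ we have $M<\lambda$ on $[0,1]$ and $\int_0^1\mathcal E\,dt\le C\lambda^2$. The process $\Psi_t\exp(-C\int_0^t(\lambda^3+\lambda\mathcal E))$, stopped when $M=\lambda$, is a non-negative supermartingale. So it exceeds $e^{\lambda^3}\Psi_0$ with probability at most $e^{-\lambda^3}$. Hence
$$\mathbb P\Big(\sup_{t\le1}\Phi_t>e^{C\lambda^3}\Phi_0\Big)\le Ce^{-\lambda^3/C},\qquad\lambda\ge CM_0.$$
Together with Lemma A.1(ii), this provides a random variable $\Upsilon_1\ge0$, with an exponential tail uniform in the data, such that
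$$\sup_{t\le1}\Phi_t\le\Phi_0e^{C_2M_0^3+\Upsilon_1},\qquad\sup_{t\le1}\|u_t\|^3\le2\|u_0\|^3+\Upsilon_1,\qquad\|u_1\|^3\le e^{-\gamma_2}\|u_0\|^3+\Upsilon_1,$$
and the same holds for $v$. Choose $A$ with $A(1-e^{-\gamma_2})=9C_2+1$. For small $\theta$ we have $\mathbb E\,e^{\theta(1+2A)\Upsilon_1}\le e^{C\theta}$. This proves the first estimate, and the second for $t\le1$.

For general $t$, use the second estimate on $[0,t-\lfloor t\rfloor]$ and the first on each remaining unit interval. ∎

## 4. Proof of the Main Theorem

For parameters $\theta,\varepsilon,\varsigma\in(0,1]$ and $u,v\in\mathcal S$, put
$$\mathfrak d(u,v)=\min\big\{\Xi^\theta/\varepsilon,\ 2+\varsigma\|u\|^2+\varsigma\|v\|^2\big\},\qquad[f]=\sup_{u\ne v}\frac{|f(u)-f(v)|}{\mathfrak d(u,v)}.$$
We choose the parameters and $q_0<1$ so that each pair $u_0\ne v_0$ in $\mathcal S$ satisfies
$$|\mathfrak P_tf(u_0)-\mathfrak P_tf(v_0)|\le q_0[f]\,\mathfrak d(u_0,v_0)\quad\text{for all bounded measurable }f, \tag{4.1}$$
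where $t$ is one of three fixed integers.

### 4.1. Coupling of nearby solutions

**Lemma 4.1.** *There are $\theta,\varepsilon$, an integer $T$, and $q_0<1$ such that, for every $\varsigma\in(0,1]$, each pair with $\mathfrak d(u_0,v_0)=\Xi_0^\theta/\varepsilon$ satisfies (4.1) with $t=1$ or $t=T$.*

*Proof.* We take $T$ large, $\theta=1/T$, and then $\varepsilon$ small. If $\|u_0\|^3+\|v_0\|^3\ge C_*+1$, then Proposition 3.1 gives (4.1) with $t=1$ and the factor $e^{-\theta}$. Otherwise the data lie in a fixed ball, and $\Phi_0^\theta\le C\varepsilon$.

*Step 1: the auxiliary process.* Let $u$ solve (1.4), and let $v$ solve
$$dv=\Big(\mathsf F(v)+\sum_{j\le N}h_je_j\Big)dt+dW,\qquad h_j=-2\Lambda\,\partial_j\Phi(u,v)\mathbf 1_{t<\tau}. \tag{4.2}$$
To define $\tau$, put
$$\mathcal I_t=\exp\Big(4\gamma_1t-\eta\int_0^t(\mathcal L(u)+\mathcal L(v))ds\Big),\qquad Z_t=\mathcal I_t\Phi_t+\frac1{4\Lambda}\int_0^t\mathcal I_s|h|^2ds.$$
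Let $\tau^u$ be the first time at which $\int_0^t\mathcal L(u)\ge K_1T$ or $\|u_t\|^3\ge\sqrt T$, and define $\tau^v$ likewise. Let $\tau^Z$ be the first time at which $Z_t\ge T\Phi_0$. Set $\tau=T\wedge\tau^u\wedge\tau^v\wedge\tau^Z$. Since $\eta K_1=\gamma_1$,
$$\Phi_t\le Te^{2\gamma_1T-4\gamma_1t}\Phi_0\quad(t\le\tau),\qquad\int_0^T|h|^2dt\le C_T\Phi_0. \tag{4.3}$$
For small $\varepsilon$ we thus have $\Phi_t\le\delta$ up to time $\tau$. By Proposition 2.7, $Z_{t\wedge\tau}$ is a non-negative supermartingale. So $\mathbb P(\tau=\tau^Z)\le1/T$.

*Step 2: Girsanov's theorem.* Since $b_j\ne0$ for $j\le N$, there is a density $\mathcal R$ such that, under $\mathcal R\,\mathbb P$, the process $v$ has the law of the solution of (1.4) issued from $v_0$. By (4.3), $\mathbb E|\mathcal R-1|^2\le C_T\Phi_0$. Lemma A.1(iii) now gives
$$\mathbb P(\tau<T)\le o(1)+C_T\Phi_0^{1/2},$$
where $o(1)\to0$ as $T\to\infty$, uniformly in the data.

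*Step 3: contraction.* Let $T$ be large. On $\{\tau=T\}$, (4.3) gives $\Xi_T\le e^{-\gamma_1T}\Xi_0$. On $\{\tau<T\}$ we have $\Xi_\tau\le e^{3\gamma_1T}\Xi_0$ and $M_\tau^3\le T$, and Proposition 3.1 applies after time $\tau$. Since $\theta T=1$,
$$\mathbb E\,\Xi_T^\theta\le\big(e^{-\gamma_1}+e^{3\gamma_1+2C_*}\mathbb P(\tau<T)\big)\Xi_0^\theta\le e^{-\gamma_1/2}\Xi_0^\theta$$
for large $T$ and then small $\varepsilon$. Finally,
$$\mathfrak P_Tf(u_0)-\mathfrak P_Tf(v_0)=\mathbb E[f(u_T)-f(v_T)]+\mathbb E\big[(1-\mathcal R)(f(v_T)-f(0))\big].$$
The first term is at most $e^{-\gamma_1/2}[f]\,\mathfrak d(u_0,v_0)$ in modulus. Lemma A.1(i), applied after time $\tau$, gives $\mathbb E\|v_T\|^4\le C_T$. So the second term is at most $C_T[f]\Phi_0^{1/2}\le C_T\varepsilon[f]\,\mathfrak d(u_0,v_0)$. Decreasing $\varepsilon$ finishes the proof. ∎

### 4.2. Distant solutions

**Lemma 4.2.** *With $\theta,\varepsilon$ as above, there are $\varsigma$, an integer $T'$, and $q_0<1$ such that all remaining pairs satisfy (4.1) with $t=T'$.*

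*Proof.* Drive both solutions by the same noise and put $\Sigma=\|u_0\|^2+\|v_0\|^2$. Thus $\mathfrak d(u_0,v_0)=2+\varsigma\Sigma$. Let $K_0\ge1$ be the constant in Lemma A.1(i) for $k=1$.

By (2.8), $\Xi^\theta\le\varepsilon$ when both arguments lie in a small ball of $X$. Lemma A.2 therefore gives $T'$ with $e^{-\gamma_2T'}\le1/4$, and $p_0\in(0,1]$, such that $\mathfrak d(u_{T'},v_{T'})\le1$ with probability at least $p_0$ whenever $\Sigma\le8K_0$. Hence
$$\mathbb E\,\mathfrak d(u_{T'},v_{T'})\le2-p_0\mathbf 1_{\Sigma\le8K_0}+\varsigma(\Sigma/4+2K_0).$$
For $\varsigma=p_0/(4K_0)$, the right-hand side is at most $(1-p_0/4)(2+\varsigma\Sigma)$. ∎

### 4.3. Conclusion of the proof

*Step 1: exponential convergence.* Let $f\in\mathrm{Lip}_\ell$. By (2.8), $|f(u)-f(v)|\le2\min\{1,C_\ell\Xi^\theta\}$, so $[f]\le C_\ell$. Proposition 3.1 and Lemma A.1(i) give $[\mathfrak P_1f]\le C[f]$. By (4.1), for integers $n\ge T\vee T'$,
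$$[\mathfrak P_nf]\le q_0\max\big\{[\mathfrak P_{n-1}f],[\mathfrak P_{n-T}f],[\mathfrak P_{n-T'}f]\big\}.$$
Hence $[\mathfrak P_nf]\le C_\ell e^{-\gamma n}$, with $\gamma>0$ independent of $\ell$. Using the Markov property at time $t-\lfloor t\rfloor$, we get
$$|\mathfrak P_tf(u)-\mathfrak P_tf(v)|\le C_\ell e^{-\gamma t}(1+\|u\|^2+\|v\|^2). \tag{4.4}$$
This holds for $u,v\in\mathcal S$, and by continuity for $u,v\in X$.

*Step 2: proof of (i).* Let $\mu_t=\mathfrak P_t^*\delta_0$. By (4.4) and Lemma A.1(i), $\|\mu_{t+s}-\mu_t\|_\ell^*\le C_\ell e^{-\gamma t}$. So the restrictions of $\mu_t$ to all half-lines $(-\ell,\infty)$ converge. The limits define a measure $\mu$ on $L^2_{\rm loc}$. By Fatou's lemma, $\mu$ is concentrated on $X$ and has moments of all orders.

The function $\mathfrak P_sf$ is bounded and $L^2_{\rm loc}$-continuous on each closed ball of $X$. The masses of $\mu_t$ outside large balls are uniformly small. Therefore
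$$\int\mathfrak P_sf\,d\mu=\lim_{t\to\infty}\int f\,d\mu_{t+s}=\int f\,d\mu,$$
and $\mu$ is stationary. Integrating (4.4) against $\lambda(du)\mu(dv)$ gives the estimate in (i). Since $\mathfrak P_tf\to\int f\,d\mu$ pointwise and boundedly, there is no other stationary measure.

*Step 3: proof of (ii).* Take $u_0=0$ in (A.1), take expectations, integrate over $[0,t]$ and divide by $t$. The measures $t^{-1}\int_0^t\mu_s\,ds$ converge to $\mu$. By Lemma A.1(i) and (iv), they have bounded moments of all orders in $X$ and bounded second moments in $H^2_{\rm loc}$. On a bounded interval,
$$\|u\|_{H^1}^2+\|u\|_{L^4}^4\le C(1+\|u\|_{L^2}^3)\|u\|_{H^2}.$$
So the flux term is uniformly integrable. It is also $L^2$-continuous on sets bounded in $H^2$. We may thus pass to the limit. Undoing the substitution which led to (1.4) gives (ii).

*Step 4: proof of (iii).* Lemma A.1(i) and (ii) hold for $u^\alpha$, uniformly in $\alpha\ge0$. Let $v$ be the undamped solution with the same data and noise. By (2.4) and Lemma 2.1, $|D_{(u,0)}\Phi|\le\Theta_L$. So (2.13) bounds the drift of $\Phi(u^\alpha,v)$ by $\Theta_L(\Phi+\alpha)$.

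Stop the processes when $M$ becomes large, and use Gronwall's inequality and (2.8). For fixed $s$ we obtain $\mathfrak P_s^\alpha f(u_0)-\mathfrak P_sf(u_0)\to0$ as $\alpha\to0$, uniformly for $f\in\mathrm{Lip}_\ell$ and for $u_0\in\mathcal S$ in balls of $X$. The Markov property at time $t-s$, Lemma A.1(i) and part (i) give
$$\limsup_{\alpha\to0}\ \sup_{t\ge s}\|\mathrm{Law}(u_t^\alpha)-\mu\|_\ell^*\le C_\ell e^{-\gamma s}(1+\|u_0\|^2).$$
Letting $s\to\infty$ completes the proof of the Main Theorem. ∎

## Appendix

### A.1. A priori estimates

Let $u$ solve (1.4) with $u_0\in\mathcal S$. Kato's identity [Kat83] and Itô's formula give, for the weights $p$ used below,
$$d\int p|u|^2=\Big[-\int p'(3|u_x|^2+3|u|^4+c|u|^2)+\int p'''|u|^2+\sum_jb_j^2\int p|e_j|^2\Big]dt+2\operatorname{Re}\int p\bar u\,dW. \tag{A.1}$$
We have $\phi'\ge a\phi$ and $\phi'''\le\frac c2\phi'$. So there is $\gamma_2>0$ such that
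$$d\|u\|^2\le(-2\gamma_2\mathcal E(u)+CB)dt+d\mathcal M,\qquad\frac{d\langle\mathcal M\rangle}{dt}\le CB\min\{\|u\|^2,\mathcal E(u)^{1/2}\}. \tag{A.2}$$
The last bound uses (1.3) and the quartic term in $\mathcal E$.

**Lemma A.1.** *(i) For $k\ge1$, $\mathbb E\|u_t\|^{2k}\le e^{-\gamma_2t}\|u_0\|^{2k}+C_k$.*

*(ii) There is a random variable $\Upsilon\ge0$ with $\mathbb P(\Upsilon\ge\lambda)\le Ce^{-\lambda^3/C}$, where $C$ does not depend on $u_0$, such that*
$$e^{\gamma_2t}\|u_t\|^2+\frac{\gamma_2}2\int_0^t\mathcal E(u_s)ds\le\|u_0\|^2+\Upsilon^2,\qquad t\le1.$$

*(iii) There is $K_1$, depending only on $B,a,c$, such that for every average $\bar n$ and every $r>0$,*
$$\lim_{T\to\infty}\sup_{\|u_0\|\le r}\mathbb P\Big(\int_0^T(\mathcal W+\bar n)(u_t)dt\ge K_1T\ \text{ or }\ \sup_{t\le T}\|u_t\|^3\ge\sqrt T\Big)=0.$$

*(iv) If $u_0=0$, then $\mathbb E\int_0^t\int\phi|u_{xx}|^2dx\,ds\le Ct$.*

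*Proof.* Part (i) follows from (A.2) and Itô's formula.

(ii) Put $\tilde{\mathcal M}_t=\int_0^te^{\gamma_2s}d\mathcal M_s$. By (A.2), $\lambda\,d\langle\tilde{\mathcal M}\rangle/dt\le\frac{\gamma_2}2\mathcal E+C\lambda^2$ for $t\le1$. So the left-hand side in (ii) is at most
$$\|u_0\|^2+C(1+\lambda^2)+\tilde{\mathcal M}_t-\lambda\langle\tilde{\mathcal M}\rangle_t.$$
The supremum of $\tilde{\mathcal M}-\lambda\langle\tilde{\mathcal M}\rangle$ exceeds $\lambda^2$ with probability at most $e^{-2\lambda^3}$.

(iii) By (A.2), the drift of $\mathcal W^k$ is at most $-\mathcal W^k+C_k$. Indeed, the dissipation is of order $\|u\|^{3/2}\mathcal W^k$ and the Itô correction is of order $\|u\|\mathcal W^k$. Hence $\int_0^T\mathcal W\le\mathcal W(u_0)+CT+\mathcal M_T'$, where $\mathbb E|\mathcal M_T'|^2\le C_rT$.

Next use (A.1) with $p=\sum_k\vartheta_k(1+e^{-a(x+k)})^{-1}$. Then $0\le p\le1$, $p'''\le a^2p'$ and $\bar n(u)\le1+C\int p'|u|^2$. Hence
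$$\int_0^T\bar n(u_t)dt\le C_{\bar n}\|u_0\|^2+CT+\mathcal M_T'',\qquad\mathbb E|\mathcal M_T''|^2\le C_rT,$$
with $C$ independent of $\bar n$ and $r$. Finally, (i) and (ii) give $\mathbb E\sup_{t\le T}\|u_t\|^{12}\le C_rT$ for $T\ge 1$. Chebyshev's inequality proves (iii).

(iv) Put $\mathsf e=|u_x|^2+|u|^4$. Integration by parts gives
$$D_{\mathsf F(u)}\int\phi\,\mathsf e=-\int\phi'\big(3|u_{xx}|^2+c\,\mathsf e+12|u|^2|u_x|^2+3(\partial_x|u|^2)^2+4|u|^6\big)+\int\phi'''\mathsf e.$$
This is at most $-3a\int\phi|u_{xx}|^2$. The Itô correction is at most $C(1+\|u\|^2)$, so (iv) follows from (i). ∎

### A.2. Irreducibility

**Lemma A.2.** *For any $r,r'>0$ and all large $T'$, there is an event of positive probability on which $\|u_{T'}\|\le r'$ whenever $\|u_0\|\le r$.*

*Proof.* The event $\sup_{t\le T'}\|W_t\|_{H^4}\le\varepsilon$ has positive probability. Put $\tilde u=u-W$. On this event, $\mathsf F(\tilde u+W)-\mathsf F(\tilde u)$ is supported in a fixed interval and is bounded by $C\varepsilon(1+|\tilde u|^2+|\tilde u_x|+|\tilde u||\tilde u_x|)$. Therefore
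$$\frac d{dt}\|\tilde u\|^2\le-2\gamma_2\mathcal E(\tilde u)+C\varepsilon(1+\mathcal E(\tilde u)).$$
For small $\varepsilon$ this gives $\|u_{T'}\|^2\le2e^{-\gamma_2T'}r^2+C\varepsilon$. ∎

### A.3. Well-posedness

*Smooth data.* The only derivative in the nonlinearity has the real coefficient $6|u|^2$. So the standard energy method [Kat83], applied to $u-W$, gives a unique local solution in $H^k$, $k\ge2$. It continues as long as its $H^2$-norm stays bounded. The function $e^{10ax}u$ solves a linear equation with dissipative principal part $-(\partial_x-10a)^3$ and bounded smooth coefficients. Hence the weighted norms persist.

The unforced flow conserves the integrals of
$$|u|^2,\qquad|u_x|^2+|u|^4,\qquad|u_{xx}|^2+6|u|^2|u_x|^2+(\partial_x|u|^2)^2+2|u|^6.$$
Their sum $\mathcal Q$ controls the $H^2$-norm, and $|D_g^k\mathcal Q|\le C\|g\|_{H^3}^k(1+\mathcal Q)$ for $k=1,2$. Itô's formula and Gronwall's inequality rule out blow-up.

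The same argument applies to the damped equation and to (4.2). For the latter, $\partial_j\Phi$ is Lipschitz for the norm of $X\cap L^2$ on sets where $(1+e^{10ax})u$ and $(1+e^{10ax})v$ are bounded in $H^4$. This follows from Lemma 2.1(c), (2.4) and $R=O(|\xi|^{-3})$. Blow-up before time $\tau$ is excluded because $\int|h|^2dt$ is bounded by (4.3).

*Data in $X$.* By (2.13) and (2.8), $\mathcal G\Phi\le\Theta_L\Phi$. Stop when $M$ becomes large, and use Lemma A.1(ii) and (2.8). For smooth data in a ball of $X$, and all $T,\ell>0$, this gives
$$\sup_{t\le T}\|u_t-v_t\|_{L^2(-\ell,\infty)}\to0\quad\text{in probability, uniformly as }\|u_0-v_0\|_\circ\to0.$$
So the solution map extends uniquely to $X$.

By Fatou's lemma, the limit belongs to $C_tL^2_{\rm loc}\cap L^\infty_tX\cap L^2_tH^1_{\rm loc}$ on bounded time intervals and satisfies Lemma A.1(i). By interpolation, the approximations converge locally in $L^4_{t,x}$, so the limit solves (1.4) in the sense of distributions. For $f\in\mathrm{Lip}_\ell$, the function $\mathfrak P_tf$ is uniformly $\|\cdot\|_\circ$-continuous on balls of $X$. This allows the Markov property to pass to the limit.

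## References

[BCK14] Y. Bakhtin, E. Cator, K. Khanin. Space-time stationary solutions for the Burgers equation. *J. Amer. Math. Soc.* 27 (2014).

[BKS20] O. Butkovsky, A. Kulik, M. Scheutzow. Generalized couplings and ergodic rates for SPDEs and other Markov models. *Ann. Appl. Probab.* 30 (2020).

[CXZZ25] Y. Chen, S. Xiang, Z. Zhang, J.-C. Zhao. Exponential mixing for the randomly forced NLS equation. arXiv:2506.10318.

[CXZZ26] Y. Chen, S. Xiang, Z. Zhang, J.-C. Zhao. Exponential mixing for Korteweg–de Vries equation with localized noise. arXiv:2608.01863.

[DO05] A. Debussche, C. Odasso. Ergodicity for a weakly damped stochastic non-linear Schrödinger equation. *J. Evol. Equ.* 5 (2005).

[EPR99] J.-P. Eckmann, C.-A. Pillet, L. Rey-Bellet. Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures. *Comm. Math. Phys.* 201 (1999).

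[Fan53] K. Fan. Minimax theorems. *Proc. Nat. Acad. Sci. USA* 39 (1953).

[GK80] V. S. Gerdjikov, E. Kh. Khristov. Expansions in products of solutions of two Dirac systems. *Math. Notes* 28 (1980).

[GMR21] N. Glatt-Holtz, V. R. Martinez, G. H. Richards. On the long-time statistical behavior of smooth solutions of the weakly damped, stochastically-driven KdV equation. arXiv:2103.12942.

[GR15] S. Grudsky, A. Rybkin. Soliton theory and Hankel operators. *SIAM J. Math. Anal.* 47 (2015).

[Hir73] R. Hirota. Exact envelope-soliton solutions of a nonlinear wave equation. *J. Math. Phys.* 14 (1973).

[HMS11] M. Hairer, J. C. Mattingly, M. Scheutzow. Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. *Probab. Theory Related Fields* 149 (2011).

[JP98] V. Jakšić, C.-A. Pillet. Ergodic properties of classical dissipative systems I. *Acta Math.* 181 (1998).

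[Kat83] T. Kato. On the Cauchy problem for the (generalized) Korteweg–de Vries equation. *Adv. Math. Suppl. Stud.* 8 (1983).

[KNS20] S. Kuksin, V. Nersesyan, A. Shirikyan. Exponential mixing for a class of dissipative PDEs with bounded degenerate noise. *Geom. Funct. Anal.* 30 (2020).

[LL26] R. Liu, K. Lu. Spectral gap for the three-dimensional damped cubic wave equation with degenerate noise. arXiv:2608.28459.

[LLS26] R. Liu, K. Lu, L. Shi. Polynomial mixing for the 3D damped cubic nonlinear Schrödinger equation with degenerate noise. arXiv:2609.08645.

[NP26] V. Nersesyan, T. Pan. Polynomial mixing for the weakly damped stochastic nonlinear Schrödinger equation on the whole space. arXiv:2609.08935.

[NZ24] V. Nersesyan, M. Zhao. Exponential mixing for the white-forced complex Ginzburg–Landau equation in the whole space. *SIAM J. Math. Anal.* 56 (2024).

[PW94] R. L. Pego, M. I. Weinstein. Asymptotic stability of solitary waves. *Comm. Math. Phys.* 164 (1994).

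[Ryb11] A. Rybkin. The Hirota τ-function and well-posedness of the KdV equation with an arbitrary step-like initial profile decaying on the right half line. *Nonlinearity* 24 (2011).

[Wei87] J. Weidmann. *Spectral Theory of Ordinary Differential Operators.* Lecture Notes in Math. 1258, Springer, 1987.
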